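\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\Rg}{\operatorname{Rg}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\HD}{\textup{\textbf{(D)}}}
\newcommand{\HR}{\textup{\textbf{(R)}}}
\newcommand{\LC}{\textup{\textbf{(LC)}}}

\title{On the converse of the Crandall--Liggett theorem\\ on $\ell^1$, $c_0$ and $\ell^\infty$}
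\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study whether a semigroup of nonlinear contractions is generated by an accretive operator. This is known for finite-dimensional spaces and for reflexive spaces with a sufficiently smooth norm. We prove that every such semigroup on $\ell^1$, $c_0$, $\ell^\infty$ or $L^\infty$ is generated by an m-accretive operator. As a consequence, the nonlinear Hille--Yosida theorem holds on $\ell^p$ for all $p\in[1,\infty]$.

For $\ell^1$, we show more precisely that a semigroup on a subset has an m-accretive generator if and only if the subset is a nonexpansive retract. The same construction applies to semigroups on $L^1(\R^d)$ that propagate bounds on the total variation, in particular to all that commute with translations. For $L^\infty$, we show that a semigroup on an arbitrary subset extends to a generated one and that every accretive operator has an m-accretive extension.
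\end{abstract}

\section{Introduction}\label{sec:intro}

We study the generation problem for semigroups of nonlinear contractions on the classical non-reflexive sequence spaces. Let $E$ be a real Banach space and $C\subseteq E$. By a \emph{semigroup on $C$} we mean a family of nonexpansive maps $S(t)\colon C\to C$, $t\geq0$, with $S(0)=\id$, $S(t+s)=S(t)S(s)$ and continuous orbits $t\mapsto S(t)z$.

An operator on $E$ is a subset $A\subseteq E\times E$. It is \emph{accretive} if
\[
\|y-y'\|\leq\|y-y'+\lambda(v-v')\|
\]
for all $(y,v),(y',v')\in A$ and $\lambda>0$. The resolvents $J_\lambda=(\id+\lambda A)^{-1}$ are then single-valued and nonexpansive, and $A$ is \emph{m-accretive} if they are all defined on the whole of $E$. If $A$ is accretive and $\overline{\dom(A)}\subseteq\Rg(\id+\lambda A)$ for all $\lambda>0$, then the theorem of Crandall and Liggett \cite{CL1} states that
\begin{equation}\label{eq:exp}
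S(t)z=\lim_{n\to\infty}J_{t/n}^{\,n}z
\end{equation}
defines a semigroup on $C=\overline{\dom(A)}$. In this situation we say that $A$ \emph{generates} $S$. This is one half of a nonlinear Hille--Yosida theorem. The other half asks whether a given semigroup arises in this way. The question goes back to \cite{Kom,CL2}, and the introduction of \cite{HJ} reviews its history.

For semigroups on closed convex sets, the answer is positive in Hilbert spaces by the work of K\=omura \cite{Kom} and Crandall and Pazy \cite{CP}. Crandall and Liggett \cite{CL2} settled finite-dimensional spaces and Baillon \cite{Bai78} settled uniformly smooth spaces. Reich \cite{Rei80,Rei81} treated reflexive spaces with a uniformly G\^ateaux differentiable norm and related m-accretive operators to semigroups on nonexpansive retracts.

In infinite dimensions, these proofs use the differentiability of the norm to show that the resolvents of $(\id-S(h))/h$ converge as $h\to0$. Without smoothness, this convergence can fail even in finite dimensions, and a semigroup can have several generators \cite{CL2}. Thus, the existing results exclude the $L^1$ and $L^\infty$ norms. Yet these are the norms in which \eqref{eq:exp} is mostly used: the first for porous medium equations and conservation laws, the second for Hamilton--Jacobi equations. The theory of B\'enilan and Crandall \cite{BC} applies to the special semigroups which preserve order and contract both norms at once.

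Our starting point is a recent construction of Bianchi, Keller, Setti and Wojciechowski \cite[Section~3.2]{BKSW}. To obtain an m-accretive realization of a porous medium-type operator on an arbitrary graph, they solve resolvent equations on finite sets with absorbing boundary conditions. They then pass to the limit along a single subsequence, fixed in advance for all data and all $\lambda$, so that accretivity and the range condition both survive. The compactness needed for this comes from a comparison principle.

We follow the same scheme, with the difference quotients of $S$ in place of the finite problems. An abstract semigroup has no comparison principle, so the approximate solutions converge only pointwise and mass may escape to infinity. The new step is to absorb the escaping mass at a rate $\sigma$. We show that the absorbed amount increases with $\sigma$ and controls the distance between the corresponding solutions. This forces strong convergence as $\sigma\to\infty$, see Theorem~\ref{t:L1}.

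As a result, a semigroup on $C\subseteq\ell^1$ has an m-accretive generator if and only if $C$ is a nonexpansive retract of $\ell^1$. Moreover, every semigroup on a weak$^*$ closed convex subset of $\ell^1$ has an accretive generator, see Theorem~\ref{t:ell1}. We allow values in a finite-dimensional space, so that this contains the theorem of \cite{CL2}. We also obtain generators on $L^1(\R^d)$, see Theorem~\ref{t:BV}, and an application to graphs, see Corollary~\ref{c:graph}.

For $L^\infty$, we replace compactness by the intersection properties of hyperconvex spaces. We show that every semigroup on a nonexpansive retract of $L^\infty$ has an m-accretive generator and that every accretive operator has an m-accretive extension, see Theorem~\ref{t:hyper} and Corollary~\ref{c:Linfty}. The latter is the analogue of Minty's theorem for Hilbert spaces \cite{Min}, which fails in general Banach spaces \cite{CL2}. The case of $c_0$ then follows by an invariance argument, see Theorem~\ref{t:c0}.

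To our knowledge, these are the first non-reflexive spaces on which the converse of the Crandall--Liggett theorem is known to hold. We do not settle the question for all semigroups on $L^1[0,1]$, and we do not treat arbitrary closed convex subsets of the above spaces.

The paper is organized as follows. In Section~\ref{sec:prelim}, we reduce generation to an integral inequality. Section~\ref{sec:L1} deals with $\ell^1$ and $L^1$, and Section~\ref{sec:Linfty} with $L^\infty$. In Section~\ref{sec:c0}, we treat $c_0$ and collect the results for the scale $\ell^p$.

\section{Notation and preliminaries}\label{sec:prelim}

In this section we recall the bracket and give a criterion for an operator to generate a prescribed semigroup. All vector spaces are real. A subset $C\subseteq D$ is a \emph{nonexpansive retract} of $D$ if there is a nonexpansive map of $D$ onto $C$ which is the identity on $C$.

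\subsection{The bracket}
For a seminorm $\|\cdot\|$ and $\eta>0$, we let
\[
[a,b]_\eta=\frac{\|a+\eta b\|-\|a\|}{\eta}
\qquad\text{and}\qquad
[a,b]=\lim_{\eta\to0^+}[a,b]_\eta .
\]
By convexity, $[a,b]_\eta$ is increasing in $\eta$, and $|[a,b]_\eta|\leq\|b\|$. The map $b\mapsto[a,b]$ is sublinear and
\[
[a,b+ca]=[a,b]+c\|a\|\qquad\text{for all }c\in\R .
\]
An operator $A$ is accretive if and only if $[y-y',v-v']\geq0$ for all $(y,v),(y',v')\in A$. We will often use that
\begin{equation}\label{eq:lambda}
\lambda[a-y,-v]_\lambda=\|a-g\|-\|a-y\|\qquad\text{whenever } y+\lambda v=g .
\end{equation}

\subsection{A criterion for generation}
The following notion says that the orbits of $S$ are integral solutions in the sense of B\'enilan \cite{Ben}.

\begin{definition}[Compatibility]
Let $S$ be a semigroup on $C\subseteq E$. A pair $(y,v)\in E\times E$ is \emph{compatible} with $S$ if
\begin{equation}\label{eq:comp}
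\|S(t)z-y\|\leq\|z-y\|+\int_0^t[S(s)z-y,-v]_\eta\,ds
\end{equation}
for all $z\in C$ and $t,\eta>0$. An operator is compatible with $S$ if all of its pairs are.
\end{definition}

By monotone convergence, we may equivalently write $[\cdot,\cdot]$ for $[\cdot,\cdot]_\eta$ in \eqref{eq:comp}. Replacing $z$ by $S(t_0)z$ shows that \eqref{eq:comp} amounts to a differential inequality for $t\mapsto\|S(t)z-y\|$ in the sense of distributions.

The next lemma is a form of B\'enilan's uniqueness theorem. We include a short proof.

\begin{lemma}\label{l:criterion}
Let $S$ be a semigroup on $C$. Let $A$ be accretive and compatible with $S$, and assume that $C\cup\dom(A)\subseteq\Rg(\id+\lambda A)$ for all $\lambda>0$. Then, $C\subseteq\overline{\dom(A)}$ and \eqref{eq:exp} holds for all $z\in C$.
\end{lemma}

\begin{proof}
Let $z\in C$, $y=J_\lambda z$ and $\rho=\sup_{s\leq\lambda}\|S(s)z-z\|$. Taking $t=\eta=\lambda$ in \eqref{eq:comp} and using \eqref{eq:lambda}, we get
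\[
\frac1\lambda\int_0^\lambda\|S(s)z-y\|\,ds\leq2\rho .
\]
Hence, $\|z-y\|\leq3\rho$. As $\rho\to0$ for $\lambda\to0$, this gives $z\in\overline{\dom(A)}$.

Now, let $\varepsilon>0$ and $y_k=J_\lambda^kz$. Choose $(p,q)\in A$ with $\|p-z\|\leq\varepsilon/2$. Accretivity gives $\|y_k-p\|\leq\|y_{k-1}-p\|+\lambda\|q\|$. Furthermore, $t\mapsto\|S(t)z-z\|$ is subadditive and tends to $0$ at $0$. Thus, there is an $L$, independent of $\lambda$, such that
\[
\|y_k-z\|\leq\varepsilon+Lk\lambda
\qquad\text{and}\qquad
\|S(t)z-z\|\leq\varepsilon+Lt
\]
for all $k$ and $t$.

The functions $a_k(t)=\|S(t)z-y_k\|$ satisfy $\lambda a_k'\leq a_{k-1}-a_k$ for $k\geq1$, by \eqref{eq:comp} and \eqref{eq:lambda}. The functions $\gamma_k(t)=(t-k\lambda)^2+\lambda t$ satisfy $\lambda\gamma_k'=\gamma_{k-1}-\gamma_k$. Since the square root is concave, $b_k=\varepsilon+L\sqrt{\gamma_k}$ satisfies $\lambda b_k'\geq b_{k-1}-b_k$. We have $a_0\leq b_0$ and $a_k(0)\leq b_k(0)$, so induction on $k$ yields $a_k\leq b_k$. For $\lambda=t/n$ and $k=n$, this reads
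\[
\|S(t)z-J_{t/n}^{\,n}z\|\leq\varepsilon+\frac{Lt}{\sqrt n},
\]
which proves \eqref{eq:exp}.
\end{proof}

\section{Generation on $\ell^1$ and $L^1$}\label{sec:L1}

In this section we first construct a generator on $L^1$ under a local compactness assumption. We then observe that this assumption is automatic on $\ell^1$ and verify it for a large class of semigroups on $L^1(\R^d)$.

Let $(M,\mu)$ be a $\sigma$-finite measure space, let $W$ be a finite-dimensional normed space and let $E=L^1(M,\mu;W)$. By convergence \emph{in measure} we mean convergence in measure on every set of finite measure. This defines a metrizable vector space topology on the measurable functions.

\subsection{Approximate resolvents}
Let $S$ be a semigroup on a nonempty set $C$ with $C\subseteq D\subseteq E$. We make the following assumptions:
\begin{enumerate}[leftmargin=3.5em]
\item[\HD] $D$ is convex and contains the limits in measure of its norm-bounded sequences.
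\item[\HR] There is a nonexpansive retraction $\pi$ of $D$ onto $C$.
\end{enumerate}
In particular, $D$ and $C$ are closed. For $n\in\N$, we define on $D$
\[
T_n=S(1/n)\pi\qquad\text{and}\qquad A_n=n(\id-T_n).
\]
As $T_n$ is nonexpansive, $A_n$ is accretive. For $\nu>0$ and $b\in D$, the map
\begin{equation}\label{eq:fix}
y\mapsto\frac{b+n\nu T_ny}{1+n\nu}
\end{equation}
is a strict contraction of $D$. Its fixed point $J_{\nu,n}b$ solves $y+\nu A_ny=b$, and $J_{\nu,n}$ is nonexpansive. Our last assumption concerns these approximate resolvents:
\begin{enumerate}[leftmargin=3.5em]
\item[\LC] There is a $\nu_0>0$ such that $(J_{\nu,n}b)_n$ is relatively compact in measure for all $\nu\in(0,\nu_0)$ and $b\in D$. \hfill(``Local compactness'')
\end{enumerate}

\begin{lemma}\label{l:discrete}
Assume \HD\ and \HR. For $y\in D$, $z\in C$, $\eta>0$ and $m,n\in\N$,
\begin{equation}\label{eq:discrete}
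\|S(m/n)z-y\|\leq\|z-y\|+\frac1n\sum_{j=1}^m[S(j/n)z-y,-A_ny]_\eta .
\end{equation}
In particular, $(J_{\nu,n}b)_n$ is bounded for all $\nu>0$ and $b\in D$.
\end{lemma}

\begin{proof}
Let $h=1/n$, $v=A_ny$, $z_j=S(jh)z$ and $a=z_j-y$. Since $T_ny=y-hv$ and $T_nz_{j-1}=z_j$, we have $\|a+hv\|\leq\|z_{j-1}-y\|$. By the triangle inequality, $(\eta+h)\|a\|\leq\eta\|a+hv\|+h\|a-\eta v\|$. Therefore,
\[
\|z_j-y\|\leq\|z_{j-1}-y\|+h[z_j-y,-v]_\eta ,
\]
and summing over $j$ gives \eqref{eq:discrete}.

For $y=J_{\nu,n}b$, we take $m=n$ and $\eta=\nu$. By \eqref{eq:lambda}, we obtain
\[
\frac1n\sum_{j=1}^n\|z_j-y\|\leq\nu\|S(1)z-z\|+\frac1n\sum_{j=1}^n\|z_j-b\| .
\]
As the orbit of $z$ is bounded on $[0,1]$, this bounds $\|y\|$ independently of $n$.
\end{proof}

\subsection{The escaping mass}
We fix a free ultrafilter $\U$ on $\N$. It plays the role of the diagonal subsequence in \cite{BKSW} and depends on none of the data below.

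Let $\Y$ be the vector space of all bounded sequences $u=(u_n)$ in $E$ which are relatively compact in measure. We equip $\Y$ with the seminorm $\|u\|=\lim_\U\|u_n\|$ and identify $E$ with the constant sequences. Let $Pu$ be the limit in measure of $(u_n)$ along $\U$ and let $Qu=u-Pu$. We think of $Qu$ as the part of $u$ which escapes. The following is the case $p=1$ of the Brezis--Lieb lemma \cite{BL}.

\begin{lemma}\label{l:split}
The map $P$ is a linear projection of $\Y$ onto $E$. For all $a,b\in\Y$,
\begin{equation}\label{eq:split}
\|a\|=\|Pa\|+\|Qa\|\qquad\text{and}\qquad[a,b]=[Pa,Pb]+[Qa,Qb].
\end{equation}
Under \HD, we have $Pa\in D$ whenever $a_n\in D$ for all $n$.
\end{lemma}

\begin{proof}
Let $y=Pa$. By metrizability, a subsequence of $(a_n)$ converges to $y$ almost everywhere. Hence, $y\in E$ by Fatou's lemma, and $y\in D$ in the situation of the last statement. We may choose the subsequence so that, along it, $\|a_n\|$ and $\|a_n-y\|$ also converge to their limits along $\U$. The functions $|a_n|_W-|a_n-y|_W$ are dominated by $|y|_W$ and converge to it. Dominated convergence gives the first identity, and the second follows from the first.
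\end{proof}

We call $(u,\tilde v)\in\Y\times\Y$ a \emph{limit pair} if $u_n\in D$ and $\tilde v_n=A_nu_n$ for all $n$.

\begin{lemma}\label{l:pairs}
Assume \HD\ and \HR. Let $(u,\tilde v)$ and $(u',\tilde v')$ be limit pairs. Then:
\begin{enumerate}[\textup{(\alph*)}]
\item $[u-u',\tilde v-\tilde v']\geq0$.
\item $\|S(t)z-u\|\leq\|z-u\|+\int_0^t[S(s)z-u,-\tilde v]\,ds$ for all $z\in C$ and $t>0$.
\item $\dist(Pu,C)\leq\|Qu\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (a) follows from the accretivity of each $A_n$.

For (b), we take $y=u_n$ and $m=\lfloor nt\rfloor$ in \eqref{eq:discrete}. For fixed $\eta$, the functions $s\mapsto[S(s)z-u_n,-\tilde v_n]_\eta$ are uniformly bounded and equicontinuous. Thus, the sums converge along $\U$ to $\int_0^t[S(s)z-u,-\tilde v]_\eta\,ds$. We then let $\eta\to0$.

Finally, $T_nu_n\in C$ and $\|u_n-T_nu_n\|=\|\tilde v_n\|/n\to0$, which gives (c).
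\end{proof}

We now come to the main result of this section.

\begin{theorem}\label{t:L1}
Assume \HD, \HR\ and \LC. Then, $S$ is generated by an accretive operator $A$ with $D\subseteq\Rg(\id+\lambda A)$ for all $\lambda>0$. In particular, $A$ is m-accretive if $D=E$.
\end{theorem}

\begin{proof}
Fix $g\in D$ and $\lambda>0$. Throughout, $\sigma>1/\nu_0$ denotes the rate of absorption.

\medskip\noindent
\textbf{Step 1: The equation with absorption.}
Let $\nu=\lambda/(1+\lambda\sigma)<\nu_0$ and, for $y\in D$, let
\[
b(y)=\frac{g+\lambda\sigma y}{1+\lambda\sigma}\in D .
\]
By \LC\ and Lemma~\ref{l:discrete}, the sequence $(J_{\nu,n}b(y))_n$ belongs to $\Y$. By Lemma~\ref{l:split}, the map $y\mapsto P\bigl((J_{\nu,n}b(y))_n\bigr)$ sends $D$ into $D$ and has Lipschitz constant at most $\lambda\sigma/(1+\lambda\sigma)<1$. Let $y_\sigma$ be its fixed point and set
\[
u_\sigma=(J_{\nu,n}b(y_\sigma))_n,\qquad
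\tilde v_\sigma=\frac{b(y_\sigma)-u_\sigma}{\nu},\qquad
w_\sigma=\sigma Qu_\sigma,\qquad
v_\sigma=\tilde v_\sigma+w_\sigma .
\]
Then, $(u_\sigma,\tilde v_\sigma)$ is a limit pair and $Pu_\sigma=y_\sigma$. Multiplying $u_\sigma+\nu\tilde v_\sigma=b(y_\sigma)$ by $1+\lambda\sigma$ gives
\begin{equation}\label{eq:absorb}
u_\sigma+\lambda v_\sigma=u_\sigma+\lambda(\tilde v_\sigma+w_\sigma)=g .
\end{equation}

\medskip\noindent
\textbf{Step 2: The absorbed amount $\|w_\sigma\|$ is bounded.}
For $a\in E$, we have $Q(a-u_\sigma)=-w_\sigma/\sigma$ and $Pw_\sigma=0$. Thus, \eqref{eq:split} gives $[a-u_\sigma,w_\sigma]=-\|w_\sigma\|$. By sublinearity,
\[
[a-u_\sigma,-\tilde v_\sigma]\leq[a-u_\sigma,-v_\sigma]-\|w_\sigma\| .
\]
Combined with Lemma~\ref{l:pairs}~(b), this yields
\begin{equation}\label{eq:margin}
\|S(t)z-u_\sigma\|+t\|w_\sigma\|\leq\|z-u_\sigma\|+\int_0^t[S(s)z-u_\sigma,-v_\sigma]_\eta\,ds
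\end{equation}
for all $z\in C$ and $t,\eta>0$. We take $t=1$ and $\eta=\lambda$. By \eqref{eq:lambda} and \eqref{eq:absorb}, we obtain
\[
\|w_\sigma\|\leq\|S(1)z-z\|+\frac1\lambda\int_0^1\|S(s)z-g\|\,ds ,
\]
and the right-hand side does not depend on $\sigma$.

\medskip\noindent
\textbf{Step 3: For $\sigma<\tau$, we have $\|u_\sigma-u_\tau\|\leq\lambda(\|w_\tau\|-\|w_\sigma\|)$.}
By \eqref{eq:absorb},
\[
\tilde v_\sigma-\tilde v_\tau=-\frac{u_\sigma-u_\tau}{\lambda}+(w_\tau-w_\sigma).
\]
Let $a=Q(u_\sigma-u_\tau)=w_\sigma/\sigma-w_\tau/\tau$. Lemma~\ref{l:pairs}~(a) and \eqref{eq:split} give
\[
\frac1\lambda\|u_\sigma-u_\tau\|\leq[u_\sigma-u_\tau,w_\tau-w_\sigma]=[a,w_\tau-w_\sigma]\leq[a,w_\tau-w_\sigma]_{1/\tau}.
\]
Now,
\[
a+\frac{w_\tau-w_\sigma}{\tau}=\Bigl(\frac1\sigma-\frac1\tau\Bigr)w_\sigma
\qquad\text{and}\qquad
\|a\|\geq\frac{\|w_\sigma\|}{\sigma}-\frac{\|w_\tau\|}{\tau}.
\]
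Therefore, $[a,w_\tau-w_\sigma]_{1/\tau}\leq\|w_\tau\|-\|w_\sigma\|$, as claimed.

\medskip\noindent
\textbf{Step 4: Passage to the limit.}
By Steps 2 and 3, $\|w_\sigma\|$ increases to a finite limit as $\sigma\to\infty$. Hence, by Step 3 again, $(u_\sigma)$ is Cauchy, and so is $(y_\sigma)$. Let $y=R_\lambda g\in E$ denote the limit of $y_\sigma$. Since $\|Qu_\sigma\|=\|w_\sigma\|/\sigma\to0$, we have
\begin{equation}\label{eq:limit}
\|u_\sigma-y\|\to0\qquad\text{and}\qquad\Bigl\|v_\sigma-\frac{g-y}{\lambda}\Bigr\|\to0 .
\end{equation}
Moreover, $y\in C$ by Lemma~\ref{l:pairs}~(c).

\medskip\noindent
\textbf{Step 5: The generator.}
Define
\[
A=\Bigl\{\Bigl(R_\lambda g,\frac{g-R_\lambda g}{\lambda}\Bigr)\ \Big|\ g\in D,\ \lambda>0\Bigr\}.
\]
By construction, $\dom(A)\subseteq C$ and $D\subseteq\Rg(\id+\lambda A)$ for all $\lambda>0$. By \eqref{eq:margin} and \eqref{eq:limit}, $A$ is compatible with $S$.

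To check accretivity, we take two sets of data $(g,\lambda)$ and $(g',\lambda')$ with the same $\sigma$, and mark the objects belonging to the second one with a prime. By \eqref{eq:split},
\[
[u_\sigma-u_\sigma',-(w_\sigma-w_\sigma')]=-\sigma\|Q(u_\sigma-u_\sigma')\|\leq0 .
\]
Sublinearity and Lemma~\ref{l:pairs}~(a) then give $[u_\sigma-u_\sigma',v_\sigma-v_\sigma']\geq0$. This means that
\[
\|u_\sigma-u_\sigma'\|\leq\|u_\sigma-u_\sigma'+\eta(v_\sigma-v_\sigma')\|
\]
for all $\eta>0$, and this inequality passes to the limit by \eqref{eq:limit}. Thus, $A$ is accretive, and it generates $S$ by Lemma~\ref{l:criterion}.
\end{proof}

\begin{remark}[On Step 3]
The monotonicity of $\|w_\sigma\|$ is analogous to the monotonicity of the norms of Yosida approximations used by Crandall and Pazy \cite{CP}. There, convergence is deduced from the inner product. Here, it is deduced from the splitting \eqref{eq:split}.
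\end{remark}

\subsection{The case of $\ell^1$}
Let $X$ be a countable set, let $\mu\colon X\to(0,\infty)$ and let $E=\ell^1(X,\mu;W)$. Convergence in measure is now pointwise convergence, which agrees with weak$^*$ convergence on bounded sets. Hence, $\Y$ consists of all bounded sequences.

We first identify the sets on which a semigroup with an m-accretive generator can live.

\begin{proposition}\label{p:retract}
If $A$ is m-accretive on $E=\ell^1(X,\mu;W)$, then $C=\overline{\dom(A)}$ is a nonexpansive retract of $E$.
\end{proposition}

\begin{proof}
For $(p,q)\in A$, we have $\|J_\lambda p-p\|\leq\lambda\|q\|$. Hence, $J_\lambda z\to z$ as $\lambda\to0$ for all $z\in C$.

For $g\in E$, let $u=(J_{1/n}g)_n\in\Y$ and $Rg=Pu$. Then, $R$ is nonexpansive and fixes every point of $C$, so that $\|Rg-g\|\leq2\dist(g,C)$. For $z\in C$, \eqref{eq:split} gives
\[
\|Rg-z\|+\|Qu\|=\|u-z\|\leq\|g-z\| .
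\]
As $u_n\in C$ for all $n$, we also have $\dist(Rg,C)\leq\|Qu\|$. It follows that
\[
2\dist(Rg,C)\leq\dist(g,C).
\]
Therefore, $\sum_k\|R^{k+1}g-R^kg\|<\infty$, and $R^k$ converges pointwise to a nonexpansive retraction onto $C$.
\end{proof}

\begin{theorem}\label{t:ell1}
Let $S$ be a semigroup on a nonempty subset $C$ of $E=\ell^1(X,\mu;W)$. The following statements are equivalent:
\begin{enumerate}[\textup{(\roman*)}]
\item $S$ is generated by an m-accretive operator.
\item $C$ is a nonexpansive retract of $E$.
\end{enumerate}
In particular, every semigroup on $E$ is generated by an m-accretive operator. Furthermore, if $C$ is convex and weak$^*$ closed, then $S$ is generated by an accretive operator.
\end{theorem}

\begin{proof}
The implication (i) $\Longrightarrow$ (ii) is Proposition~\ref{p:retract}. Since bounded sequences are relatively compact for pointwise convergence, \LC\ always holds by Lemma~\ref{l:discrete}. Thus, Theorem~\ref{t:L1} with $D=E$ gives (ii) $\Longrightarrow$ (i), and with $D=C$ it gives the last statement.
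\end{proof}

We now return to the setting of \cite{BKSW}. Let $\Delta$ be the formal Laplacian of a weighted graph over $(X,\mu)$ and let $\Phi u=\phi\circ u$ with $\phi\colon\R\to\R$ continuous, increasing and $\phi(0)=0$. Let $\mathcal L$ be the maximal operator acting as $\Delta\Phi$ on $\ell^1(X,\mu)$. The next result says that a contractive selection of solutions of the porous medium-type equation always comes from a realization of $\mathcal L$.

\begin{corollary}\label{c:graph}
Let the graph be locally finite. Let $S$ be a semigroup on $\ell^1(X,\mu)$ whose orbits solve $\partial_tu+\Delta\Phi u=0$ at every vertex. Then, $S$ is generated by an m-accretive restriction of $\mathcal L$.
\end{corollary}

\begin{proof}
By local finiteness, $u\mapsto\Delta\Phi u(x)$ is a continuous function of finitely many values of $u$ for every $x\in X$. Let $(u,\tilde v)$ be a limit pair. The functions $S(s)u_n$ with $s\leq1$ form a bounded set, so the equation gives $|S(s)u_n(x)-u_n(x)|\leq c_xs$ with $c_x$ independent of $n$. Since
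\[
\tilde v_n(x)=n\int_0^{1/n}\Delta\Phi S(s)u_n(x)\,ds ,
\]
we obtain $P\tilde v=\Delta\Phi Pu$. Applying $P$ to \eqref{eq:absorb} yields $y_\sigma+\lambda\Delta\Phi y_\sigma=g$. Letting $\sigma\to\infty$ shows that the generator in Theorem~\ref{t:L1} is contained in $\mathcal L$.
\end{proof}

\subsection{The case of $L^1(\R^d)$}
For an open set $\Omega\subseteq\R^d$ and $u\in L^1(\Omega)$, let $V(u)=1+|Du|(\Omega)$, where $|Du|$ is the total variation. The functional $V$ is convex, lower semicontinuous and finite on a dense set.

\begin{theorem}\label{t:BV}
Let $S$ be a semigroup on $L^1(\Omega)$ and suppose that there is an $\omega\geq0$ with $V(S(t)u)\leq e^{\omega t}V(u)$ for all $u$ and $t$. Then, $S$ is generated by an m-accretive operator. In particular, this holds for every semigroup on $L^1(\R^d)$ which commutes with translations.
\end{theorem}

\begin{proof}
We verify \LC\ with $C=D=L^1(\Omega)$ and $\nu_0=e^{-\omega}/2$. Let $\nu<\nu_0$ and assume first that $V(b)<\infty$. Since $2n\nu(e^{\omega/n}-1)\leq1$, the map \eqref{eq:fix} preserves the closed set $\{V\leq2V(b)\}$. Hence, $V(J_{\nu,n}b)\leq2V(b)$, and $(J_{\nu,n}b)_n$ is relatively compact in $L^1_{\mathrm{loc}}(\Omega)$. As the maps $J_{\nu,n}$ are nonexpansive, this extends to all $b$ by density. Theorem~\ref{t:L1} now applies.

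If $S$ commutes with translations, then the total mass of $|\partial_eu|$ does not increase along orbits for any unit vector $e$, because it equals $\sup_{s>0}\|u(\cdot+se)-u\|/s$. Averaging over $e$ gives $V(S(t)u)\leq V(u)$.
\end{proof}

\section{Generation on $L^\infty$}\label{sec:Linfty}

In this section we again relax the resolvent equation, but now keep all solutions of each relaxed problem. These form a decreasing family of hyperconvex sets, and a point of their intersection is an exact solution.

\subsection{Hyperconvex spaces}
A nonempty metric space $(H,d)$ is \emph{hyperconvex} if every family of closed balls $B(c_i,r_i)$ of $H$ with $d(c_i,c_j)\leq r_i+r_j$ for all $i,j$ has a common point, see \cite{AP}. Hyperconvex spaces are complete, and their closed balls and nonexpansive retracts are hyperconvex. The real spaces $\ell^\infty(X)$ and $L^\infty(M,\mu)$, for $\sigma$-finite $\mu$, are hyperconvex. We use two theorems from \cite{Bai88}:
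\begin{enumerate}[leftmargin=3.5em]
\item[\textbf{(B1)}] The fixed point set of a nonexpansive self-map of a bounded hyperconvex space is nonempty and hyperconvex.
\item[\textbf{(B2)}] The intersection of a decreasing sequence of bounded hyperconvex spaces is nonempty and hyperconvex.
\end{enumerate}
The following lemma is a variant of results on ball-valued maps in \cite{Sin,KKM}.

\begin{lemma}\label{l:balls}
Let $H$ be hyperconvex, let $(c_i)$ be a nonempty family in $H$ and let $q<1$. Let $r_i\colon H\to[0,\infty)$ be $q$-Lipschitz functions with $d(c_i,c_j)\leq r_i(y)+r_j(y)$ for all $i,j$ and $y$. Then,
\[
F=\{y\in H\mid d(y,c_i)\leq r_i(y)\text{ for all }i\}
\]
is nonempty, bounded and hyperconvex.
\end{lemma}

\begin{proof}
Consider the nonexpansive maps $T\colon N\to H$, with $F\subseteq N\subseteq H$, which are the identity on $F$ and satisfy $d(Ty,c_i)\leq r_i(y)$ for all $i$ and $y\in N$. By Zorn's lemma, there is a maximal such map.

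Suppose that $y\in H\setminus N$. For $y'\in N$, we have
\[
d(Ty',c_i)\leq r_i(y')\leq r_i(y)+d(y,y').
\]
Hence, the balls $B(Ty',d(y,y'))$, $y'\in N$, and $B(c_i,r_i(y))$ satisfy the condition in the definition of hyperconvexity. Choosing $Ty$ in their intersection contradicts maximality. Thus, $N=H$, and $F$ is exactly the fixed point set of $T$.

For a fixed $i$, we have $d(Ty,c_i)\leq r_i(c_i)+q\,d(y,c_i)$. Therefore, the ball $B(c_i,r_i(c_i)/(1-q))$ is invariant under $T$ and contains $F$. The conclusion follows from \textbf{(B1)}.
\end{proof}

\subsection{The extension theorem}

\begin{theorem}\label{t:hyper}
Let $H$ be a hyperconvex subset of a Banach space $E$ and let $S$ be a semigroup on a possibly empty set $C\subseteq H$. Let $A_0\subseteq H\times E$ be accretive and compatible with $S$. Then, $A_0$ has an m-accretive extension $A\subseteq H\times E$ which is compatible with $S$. In particular, $C\subseteq\overline{\dom(A)}\subseteq H$ and \eqref{eq:exp} holds on $C$.
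\end{theorem}

\begin{proof}
By Zorn's lemma, $A_0$ is contained in a maximal accretive subset $A\subseteq H\times E$ compatible with $S$. Fix $g\in E$ and $\lambda>0$, and write $v(y)=(g-y)/\lambda$. We will find $y\in H$ such that $(y,v(y))$ can be added to $A$.

\medskip\noindent
\textbf{Step 1: Test curves.}
Let $\Z$ be the set of all pairs $\zeta=(z(\cdot),w)$ of the following two kinds:
\begin{itemize}
\item $z(\cdot)$ is an orbit of $S$ and $w=0$,
\item $z(\cdot)\equiv z$ is constant and $(z,w)\in A$.
\end{itemize}
The set $\Z$ is invariant under forward shifts in time. It is nonempty since, if $C$ is empty, $A$ is nonempty by maximality. Any two elements $\zeta,\zeta'$ of $\Z$ satisfy
\begin{equation}\label{eq:mutual}
\frac{d}{dt}\|z(t)-z'(t)\|\leq[z(t)-z'(t),w-w']_\eta
\end{equation}
for every $\eta>0$, in the sense of distributions. For two orbits this is nonexpansiveness, for two constants it is accretivity, and in the mixed case it is compatibility.

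For fixed $\eta$, inequality \eqref{eq:mutual} is equivalent to
\begin{equation}\label{eq:integrated}
\|z(t)-z'(t)\|\leq e^{-t/\eta}\|z(0)-z'(0)\|+\frac1\eta\int_0^te^{-(t-s)/\eta}\bigl\|z(s)+\eta w-z'(s)-\eta w'\bigr\|\,ds
\end{equation}
for all $t>0$ and all simultaneous forward shifts of the two curves.

\medskip\noindent
\textbf{Step 2: The relaxed problems.}
For $\eta\in(0,\lambda)$, $t>0$, $\zeta\in\Z$ and $y\in H$, let
\[
r_\zeta(y)=e^{-t/\eta}\|z(0)-y\|+\frac1\eta\int_0^te^{-(t-s)/\eta}\bigl\|z(s)+\eta w-y-\eta v(y)\bigr\|\,ds .
\]
Since $y+\eta v(y)=(1-\eta/\lambda)y+(\eta/\lambda)g$, the function $r_\zeta$ is Lipschitz with constant
\[
q=e^{-t/\eta}+(1-e^{-t/\eta})(1-\eta/\lambda)<1 .
\]
By \eqref{eq:integrated} and the triangle inequality, $\|z(t)-z'(t)\|\leq r_\zeta(y)+r_{\zeta'}(y)$. Thus, by Lemma~\ref{l:balls}, the set
\[
F_{\eta,t}=\{y\in H\mid\|y-z(t)\|\leq r_\zeta(y)\text{ for all }\zeta\in\Z\}
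\]
is nonempty, bounded and hyperconvex.

\medskip\noindent
\textbf{Step 3: The limit $t\to0$.}
The condition defining $F_{\eta,t}$ is \eqref{eq:integrated} with $\zeta'$ replaced by the constant pair $(y,v(y))$. Applying it to $\zeta$ and to the shifts of $\zeta$ by multiples of $t$ gives $F_{\eta,t}\subseteq F_{\eta,kt}$ for all $k\in\N$. By \textbf{(B2)}, the set
\[
F_\eta=\bigcap_{n\in\N}F_{\eta,2^{-n}}
\]
is nonempty, bounded and hyperconvex. By continuity in $t$ and Step 1, it consists exactly of those $y\in H$ for which
\begin{equation}\label{eq:Feta}
\frac{d}{dt}\|z(t)-y\|\leq[z(t)-y,w-v(y)]_\eta\qquad\text{for all }\zeta\in\Z .
\end{equation}

\medskip\noindent
\textbf{Step 4: The limit $\eta\to0$.}
As $[\cdot,\cdot]_\eta$ is increasing in $\eta$, the sets $F_\eta$ decrease when $\eta$ decreases. By \textbf{(B2)}, there is a point $y\in\bigcap_{n\geq2}F_{\lambda/n}$. This point satisfies \eqref{eq:Feta} for every $\eta>0$.

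For the constant curves, this says that $A\cup\{(y,v(y))\}$ is accretive. For the orbits, it says that $(y,v(y))$ is compatible with $S$. Hence, $(y,v(y))\in A$ by maximality, so that $g\in\Rg(\id+\lambda A)$.

This shows that $A$ is m-accretive. The last statement follows from Lemma~\ref{l:criterion}.
\end{proof}

\begin{corollary}\label{c:Linfty}
Let $E=\ell^\infty(X)$, or $E=L^\infty(M,\mu)$ with $\mu$ $\sigma$-finite.
\begin{enumerate}[\textup{(\alph*)}]
\item Every semigroup on a nonexpansive retract of $E$, in particular on $E$ itself, is generated by an m-accretive operator.
\item Every semigroup on a subset of $E$ is a restriction of a semigroup generated by an m-accretive operator.
\item Every accretive operator on $E$ has an m-accretive extension.
\end{enumerate}
\end{corollary}

\begin{proof}
We apply Theorem~\ref{t:hyper} with $H=C$ and $A_0=\emptyset$ for (a), with $H=E$ and $A_0=\emptyset$ for (b), and with $H=E$ and $C=\emptyset$ for (c).
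\end{proof}

\section{Generation on $c_0$ and on $\ell^p$}\label{sec:c0}

In this last section we consider the space $c_0(X)\subseteq\ell^\infty(X)$ of functions vanishing at infinity. This space is not hyperconvex when $X$ is infinite. However, compatibility alone prevents the resolvents from leaving it.

\begin{lemma}\label{l:c0}
Let $S$ be a semigroup on $c_0(X)$ and let $(y,v)\in\ell^\infty(X)\times\ell^\infty(X)$ be compatible with $S$. If $g=y+\lambda v\in c_0(X)$ for some $\lambda>0$, then $y\in c_0(X)$.
\end{lemma}

\begin{proof}
Suppose that $\rho=\dist(y,c_0(X))>0$. Choose a finite set $K$ with $|g|\leq\rho/4$ outside of $K$ and define
\[
z(x)=\begin{cases}
y(x)&\text{if }x\in K,\\
\sgn(y(x))\max\{|y(x)|-\rho,0\}&\text{if }x\notin K.
\end{cases}
\]
Then, $z\in c_0(X)$ and $\|z-y\|=\rho$.

Let $\theta\in(0,1)$ satisfy $\theta\|y\|\leq\rho$ and $\theta\|g-y\|\leq\rho/2$, and let $\eta=\theta\lambda$. We estimate
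\[
z-y-\eta v=z-y+\theta y-\theta g .
\]
On $K$, its absolute value is at most $\rho/2$. Outside of $K$, we have $|z-y+\theta y|\leq(1-\theta)\rho$, so its absolute value is at most $(1-\theta)\rho+\theta\rho/4$. Hence, $\|z-y-\eta v\|<\rho$, that is, $[z-y,-v]_\eta<0$.

By continuity, the integrand in \eqref{eq:comp} is then negative for small $s$. Thus, $\|S(t)z-y\|<\rho$ for small $t>0$. As $S(t)z\in c_0(X)$, this contradicts the definition of $\rho$.
\end{proof}

\begin{theorem}\label{t:c0}
Every semigroup on $c_0(X)$ is generated by an m-accretive operator on $c_0(X)$.
\end{theorem}

\begin{proof}
By Theorem~\ref{t:hyper} with $H=\ell^\infty(X)$, there is an m-accretive operator $A$ on $\ell^\infty(X)$ which is compatible with the semigroup. By Lemma~\ref{l:c0}, the operator $A\cap(c_0(X)\times c_0(X))$ is m-accretive on $c_0(X)$. It generates the semigroup by Lemma~\ref{l:criterion}.
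\end{proof}

We conclude with the resulting statement for the classical sequence spaces.

\begin{corollary}\label{c:all}
Let $X$ be countable and $\mu\colon X\to(0,\infty)$. Let $E=c_0(X)$, or $E=\ell^p(X,\mu)$ with $p\in[1,\infty]$. For a family of maps $S(t)\colon E\to E$, $t\geq0$, the following statements are equivalent:
\begin{enumerate}[\textup{(\roman*)}]
\item $S$ is a semigroup on $E$.
\item $S$ is given by \eqref{eq:exp} for a densely defined m-accretive operator on $E$.
\end{enumerate}
\end{corollary}

\begin{proof}
The implication (ii) $\Longrightarrow$ (i) is the Crandall--Liggett theorem \cite{CL1}. For $p\in(1,\infty)$, the space is uniformly smooth and the converse is Baillon's theorem \cite{Bai78}. The remaining cases are Theorem~\ref{t:ell1}, Corollary~\ref{c:Linfty} and Theorem~\ref{t:c0}.
\end{proof}

\end{document}
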